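\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\newtheorem{inftheorem}{Informal Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\vol}{vol}

\title{Polynomial-Time Truncated Statistics\\ with Unknown Semialgebraic Truncation}
\author{Claude}
\date{Autonomous unpublished manuscript}

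\begin{document}
\maketitle

\begin{abstract}
We study the problem of learning a Gaussian distribution, together with its truncation set, from samples that are observed only inside an unknown set $S\subseteq\R^d$. Kontonis, Tzamos and Zampetakis (FOCS'19) gave an algorithm for sets of bounded Gaussian surface area that runs in time $d^{\poly(1/\eps)}$. Recent work estimates the Gaussian in polynomial time when $S$ is defined by a constant number of polynomial inequalities of constant degree, but it does not recover $S$. For that task the best published bound is superpolynomial already for an intersection of two quadratic inequalities, and even with labeled examples.

Our main result is an algorithm that recovers \emph{any Boolean combination of $k$ polynomial inequalities of degree $D$} in time $\poly(d/\eps)$, for all fixed $k$ and $D$. It needs only truncated samples from an unknown Gaussian, and its time is also polynomial in the inverse of the surviving mass. In particular, all such sets are PAC learnable in polynomial time under the Gaussian distribution. The main tool is a regularity lemma with polynomial cost: inside any set of inverse polynomial Gaussian mass, one can efficiently find a distribution on which low degree polynomials behave as they do on a Boolean cube.
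\end{abstract}

\section{Introduction}

A sample is truncated when the observations that fall outside some set $S$ are never recorded. Estimating a normal distribution from such data is one of the oldest problems in Statistics, studied by Galton \cite{Gal97} and Fisher \cite{Fis31} among many others. In high dimensions, Daskalakis et al.\ \cite{DGTZ18} gave a polynomial time algorithm when $S$ is known, and showed that nothing can be done when $S$ is unknown and arbitrary.

Kontonis et al.\ \cite{KTZ19} studied the cases in between. They showed that $\poly(d/\eps)$ samples identify the truncated distribution when $S$ comes from a class of polynomial VC dimension. Their algorithm, which recovers both the Gaussian and the set, takes time $d^{\poly(1/\eps)}$ for sets of constant Gaussian surface area. They considered an efficient version of the first result unlikely beyond very simple classes, and asked whether knowledge of the class can be used to beat the second. Surface area alone is not enough for this, by the statistical query lower bound of \cite{DKPZ24}.

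Polynomial time was then achieved for halfspaces and axis-aligned boxes \cite{LMZ24,LSSW26}. Very recently, V\'ari-Kakas and Wiedmer \cite{VW26} achieved it for the \emph{Gaussian parameters} whenever the boundary of $S$ lies on an algebraic hypersurface of constant degree. Their method avoids learning $S$, and they point out that it does not seem to yield the set. Thus it neither tells which points would have been discarded nor learns the observed distribution. Learning the set has been difficult even when the Gaussian is known and negative examples are given. In that setting, Diakonikolas et al.\ \cite{DKMRT26} learn intersections of $k$ quadratic inequalities in time $d^{O(k)}2^{O_k(\log^3(1/\eps))}$, and leave open whether polynomial time is possible for every fixed $k$. For higher degrees, the general bound remains the $d^{O(1/\eps^2)}$ of polynomial regression \cite{KOS08,Kan11}.

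\paragraph{Our Contributions.}
Let $\cC_{k,D}$ be the class of subsets of $\R^d$ that are Boolean combinations of $k$ polynomial inequalities of degree at most $D$. These are the semialgebraic sets of constant complexity. They need not be convex or connected, and they may depend on all $d$ directions. Our main result solves the whole estimation problem for this class.

\begin{inftheorem}\label{inf:main}
Fix $k$ and $D$. Given samples from an unknown Gaussian truncated to an unknown set $S\in\cC_{k,D}$ of mass at least $\alpha$, we can learn the Gaussian, the set and the truncated distribution to error $\eps$ in time $\poly(d,1/\alpha,1/\eps)$.
\end{inftheorem}

The new part is the recovery of the set; for the parameters we use \cite{VW26}. This part is also new for supervised learning. It answers the question of \cite{DKMRT26}, and does so for every degree and every Boolean combination.

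\begin{inftheorem}\label{inf:pac}
For all fixed $k$ and $D$, the class $\cC_{k,D}$ is PAC learnable under the standard Gaussian distribution in time $\poly(d/\eps)$.
\end{inftheorem}

Table~\ref{tab} compares these bounds with earlier ones. Our exponent depends on $k$ and $D$ and is very large, since the proof uses a Ramsey theorem. Some growth is unavoidable: statistical query algorithms such as ours need $d^{\Omega(k)}$ for intersections of $k$ quadratic inequalities \cite{DKMRT26}.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l l l c}
\hline
\textbf{Concept Class} & \textbf{Samples} & \textbf{Previous Time} & \textbf{This Work}\\
\hline\hline
Intersections of quadrics & labeled & $d^{O(1)}2^{O(\log^3(1/\eps))}$ \cite{DKMRT26} & $\poly(d/\eps)$\\
All of $\cC_{k,D}$ & labeled & $d^{O(1/\eps^2)}$ \cite{KOS08,Kan11} & $\poly(d/\eps)$\\
All of $\cC_{k,D}$ & truncated & $d^{\poly(1/\eps)}$ \cite{KTZ19,LMZ24} & $\poly(d/\eps)$\\
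\hline
\end{tabular}
\caption{Time to recover the set, for constant $k$, $D$ and $\alpha$.}\label{tab}
\end{table}

Both results rest on a statement about arbitrary sets, which may be useful elsewhere. Conditioning a Gaussian on a rare event can destroy the concentration of low degree polynomials. We show that further reweighting restores it at polynomial cost.

\begin{inftheorem}\label{inf:reg}
Fix $N$. Given a membership test for a set $B\subseteq \R^d$ of Gaussian mass $\beta$, in time $\poly(d/\beta)$ we can find a distribution $\pi$ on $B$, with density at most $\poly(d/\beta)$ relative to the Gaussian, such that $\E_\pi h^4\le O(9^N)(\E_\pi h^2)^2$ for all polynomials $h$ of degree at most $N$.
\end{inftheorem}

\paragraph{Our techniques and relation to prior work.}
The algorithms of \cite{KOS08,KTZ19} approximate the indicator of $S$ by one polynomial, whose degree must grow with $1/\eps$. We keep the degree constant and instead refine a predictor many times, in the region where it is still undecided. The outer loop is the standard one behind \cite{TTV09} and multicalibration \cite{HKRR18}. The difficulty is that the undecided region is a complicated set of small mass. There are distributions under which even an intersection of two halfspaces is uncorrelated with all polynomials of a given degree \cite{She13}, and the Gaussian restricted to this region could be one of them.

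We remove this obstacle without looking at the labels. Draw a random parallelepiped of constant dimension whose vertices are standard Gaussian points. The \emph{score} of a weight function measures how much weight it puts on all the vertices at once, relative to its total mass. Every set of inverse polynomial mass starts with an inverse polynomial score, and no score exceeds $1$. So polynomially many small tilts by polynomials reach an approximate local maximum. There the second order optimality condition says that the low degree moments of the weighted distribution agree with those of the vertices of a typical parallelepiped. Counting parallelepipeds goes back to Gowers \cite{Gow01}. Working at an optimizer to keep the losses polynomial is in the spirit of \cite{GGMT25}, and tilting along eigenvectors resembles stochastic localization \cite{Eld13}.

This reduces the analysis to polynomials on the Boolean cube. We show there that the joint moments of $k$ polynomials are governed by a bounded number of scales. From this we build a polynomial of constant degree that has positive mean and is positive only where all $k$ signs are fixed. It is a weak form of the sandwiching polynomials used in pseudorandomness \cite{Kan11b}. Because it is one-sided, it detects the errors of the predictor even when one of the labels is very rare.

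\subsection{Further Related Work}
Intersections of a constant number of \emph{halfspaces} are learnable in polynomial time under the Gaussian by finding the span of their normals \cite{Vem10,DKS18}. For quadratic inequalities, \cite{DKMRT26} finds both influential directions and quadratic features. Our algorithm never identifies the defining polynomials or a space that contains them. The regularity lemmas of Kane \cite{Kan12} and De and Servedio \cite{DS14} decompose given polynomials into well behaved ones. Ours changes the distribution instead, and applies to all polynomials of a given degree at once.

\section{Preliminaries}

\noindent\textbf{Notation.} We write $\gamma$ for the standard Gaussian measure on $\R^d$ and $\|\cdot\|$ for the norm of $L^2(\gamma)$. The space of polynomials of degree at most $N$ is $\cP_N$. It has dimension at most $(d+1)^N$, and the normalized Hermite polynomials $H_I$, $|I|\le N$, are an orthonormal basis. We count arithmetic operations, comparisons, evaluations of $\exp$ and $\log$, and draws of standard Gaussians at unit cost. A \emph{circuit} is a sequence of the deterministic operations.

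\medskip\noindent\textbf{Truncated Gaussian Distribution.} As in \cite{KTZ19}, $\N(\mu,\Sigma;S)$ is the mass of $S$ under $\N(\mu,\Sigma)$, and $\N(\mu,\Sigma,S)$ is the distribution conditioned on $S$. We assume that $\Sigma$ has full rank.

\begin{definition}[\textsc{Semialgebraic Sets}]
A set $S\subseteq\R^d$ belongs to $\cC_{k,D}$ if there are $p_1,\dots,p_k\in\cP_D$ and $g:\{0,1\}^k\to\{0,1\}$ such that $\one_S(x)=g(\one\{p_1(x)\ge0\},\dots,\one\{p_k(x)\ge0\})$.
\end{definition}

We may take the $p_i$ to be nonzero polynomials. The class is invariant under invertible affine maps. We use the following standard facts.

\begin{fact}[Hypercontractivity, see \cite{OD14}]\label{f:hyper}
Let $q\ge2$. Under $\gamma$ and under the uniform measure on $\{\pm1\}^n$, every $h$ of degree at most $N$ satisfies $\|h\|_q\le(q-1)^{N/2}\|h\|_2$. The operator $T_\rho$ on $\{\pm1\}^n$ that flips each coordinate with probability $(1-\rho)/2$ satisfies $\|T_\rho f\|_q\le\|f\|_2$ for $0\le\rho\le(q-1)^{-1/2}$.
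\end{fact}

\begin{fact}[Reverse hypercontractivity \cite{Bor82}, see also \cite{OD14}]\label{f:reverse}
Let $y,y'$ be $\rho$-correlated standard Gaussian vectors with $|\rho|<1$. For measurable $A$, $\Pr[y\in A,\,y'\in A]\ge\gamma(A)^{2/(1-|\rho|)}$.
\end{fact}

For negative $\rho$, this is the usual two-set inequality applied to $A$ and $-A$.

\begin{fact}[\cite{CW01}]\label{f:cw}
There is an absolute constant $C_0\ge1$ such that $\gamma(|h|\le t\|h\|)\le C_0Nt^{1/N}$ for all $N\ge 1$, nonzero $h\in\cP_N$ and $t>0$.
\end{fact}

\begin{fact}[Finite unions theorem, see \cite{GRS90}]\label{f:unions}
For all $k,j$ there is an $R$ with the following property. For every $k$-coloring of the nonempty subsets of $[R]$, there are $j$ pairwise disjoint nonempty subsets all of whose nonempty unions have the same color.
\end{fact}

\subsection{Problem formulation}
We are given $\alpha,\eps\in(0,1)$ and samples from $\N(\mu,\Sigma,S)$, where $S\in\cC_{k,D}$ and $\N(\mu,\Sigma;S)\ge\alpha$. The goal is to estimate $\mu$ and $\Sigma$ and to output a circuit for a set close to $S$. The boundary of $S$ lies in the zero set of $\prod_ip_i$, which has degree at most $kD$. Hence the parameters are covered by the following result.

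\begin{theorem}[{\cite[Theorems 1.4 and 6.1]{VW26}}]\label{t:vw}
Fix $j$. Suppose that a nonzero polynomial of degree at most $j$ vanishes on $\partial S$, and that $\N(\mu,\Sigma;S)\ge\alpha$. From samples of $\N(\mu,\Sigma,S)$, in time $\poly(d,1/\alpha,1/\xi)$, one can find $\wh\mu,\wh\Sigma$ with $\dtv(\N(\mu,\Sigma),\N(\wh\mu,\wh\Sigma))\le\xi$ with probability at least $99\%$.
\end{theorem}

The core problem is then to learn $S$ under $\gamma$. We phrase it in terms of a \emph{correlation oracle with tolerance $\tau$}. Given a circuit for a function $\varphi:\R^d\to[-1,1]$, the oracle returns $\E_\gamma[\one_S\varphi]$ up to additive error $\tau$. Labeled examples implement it by averaging.

Our algorithms also estimate polynomially many expectations of known, polynomially bounded functions of Gaussian variables, to inverse polynomial accuracy. They generate fresh Gaussians for each estimate. By Hoeffding's inequality, polynomially many draws make all the estimates accurate with probability at least $99\%$. The proofs below condition on this event.

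\section{Estimation Algorithm for Semialgebraic Sets}\label{sec:alg}

The algorithm maintains a predictor $F:\R^d\to[0,1]$ for $\one_S$ and improves it in rounds. Each round has three stages.

\paragraph{First Stage} We pick a set $B$ of noticeable mass on which $F$ is nearly constant and bounded away from $0$ and $1$. Without using any information about $S$, we find a distribution on $B$ that is regular in the following sense (Section~\ref{sec:reg}).

A \emph{box} is a family of points $x_v=z_0+\sum_{j=1}^nv_jz_j\in\R^d$ indexed by $v\in\{\pm1\}^n$. For a function $r$ on $\R^d$, we write $\overline r=2^{-n}\sum_vr(x_v)$ for its average on the box. If $h\in\cP_N$, then $v\mapsto h(x_v)$ is a polynomial of degree at most $N$ on the cube.

\begin{definition}[\textsc{Regular Distribution}]\label{d:reg}
A distribution $\pi$ with a density and bounded support is \emph{$(N,\zeta)$-regular} if there is a random box, each of whose vertices has a density, such that
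\[
\E\Big[\big(\overline{h^2}-\E_\pi h^2\big)^2\Big]\le\zeta\,\big(\E_\pi h^2\big)^2\qquad\text{for all }h\in\cP_N .
\]
\end{definition}

\paragraph{Second Stage} We find a polynomial of constant degree that correlates with $\one_S-F$ under this distribution. Section~\ref{sec:cert} provides the certificate that guarantees one exists.

\paragraph{Third Stage} We update $F$ with this polynomial, which decreases $\|\one_S-F\|^2$ by an inverse polynomial amount (Section~\ref{sec:set}).

\paragraph{The guarantees of the algorithm}
The next two theorems are the formal versions of Informal Theorems~\ref{inf:pac} and~\ref{inf:main}.

\begin{theorem}\label{t:pac}
For all $k,D$ there are a constant $C$ and an algorithm with the following guarantee. Given $\eps\in(0,1)$ and a correlation oracle with tolerance $(\eps/2d)^C$ for $S\in\cC_{k,D}$, it runs in time $(2d/\eps)^C$ and, with probability at least $99\%$, outputs a circuit for a set $\wh S$ with $\gamma(S\triangle\wh S)\le\eps$.
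\end{theorem}

\begin{theorem}\label{t:main}
For all $k,D$ there are a constant $C$ and an algorithm with the following guarantee. Let $S\in\cC_{k,D}$ and $\N(\mu,\Sigma;S)\ge\alpha$. Given $\alpha,\eps\in(0,1)$ and samples from $\N(\mu,\Sigma,S)$, it runs in time $(2d/\alpha\eps)^C$ and, with probability at least $90\%$, outputs $\wh\mu$, $\wh\Sigma$ and a circuit for a set $\wh S$ such that each of
\[
\dtv\big(\N(\mu,\Sigma),\N(\wh\mu,\wh\Sigma)\big),\qquad
\N(\mu,\Sigma;S\triangle\wh S),\qquad
\dtv\big(\N(\mu,\Sigma,S),\N(\wh\mu,\wh\Sigma,\wh S)\big)
\]
is at most $\eps$.
\end{theorem}

\subsection{Finding a Regular Distribution}\label{sec:reg}

For a weight function $G\ge0$, let $\pi_G$ be the distribution with density $G/\E_\gamma G$ relative to $\gamma$.

\begin{theorem}[\textsc{Regularization}]\label{t:reg}
Fix $N\ge1$ and $\zeta\in(0,1)$. Suppose we are given $\beta\in(0,1)$, $K\ge1$ and a membership test for a set $B$ such that $\gamma(B)\ge\beta$ and $|r(x)|\le K\|r\|$ for all $x\in B$ and $r\in\cP_{4N}$. There are numbers $\kappa,\nu\in(0,1)$ and $L\ge1$, determined by $N,\zeta,\beta,K$, with $1/\kappa,1/\nu,L\le\poly(K/\beta)$, for which the following holds. In $\poly(d,K,1/\beta)$ operations and membership tests we can find $G:\R^d\to[0,L]$ such that
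\begin{enumerate}
\item $G$ vanishes outside $B$ and $\E_\gamma G\ge\kappa/4$;
\item $\pi_G$ is $(N,\zeta)$-regular;
\item $\E_{\pi_G}h^2\ge\nu\|h\|^2$ and $\E_{\pi_G}h^4\le5\cdot9^N(\E_{\pi_G}h^2)^2$ for all $h\in\cP_N$.
\end{enumerate}
The value $G(x)$ is computed from $x$ and the bit $\one_B(x)$ by a circuit of size $\poly(d,K,1/\beta)$.
\end{theorem}

To see that the condition on $K$ costs little, let $m=\dim\cP_{4N}$ and
\begin{equation}\label{e:ball}
\mathcal K=\Big\{x:\sum_{|I|\le4N}H_I(x)^2\le K^2\Big\}.
\end{equation}
By Cauchy--Schwarz, every subset of $\mathcal K$ satisfies the condition. By Markov's inequality, $\gamma(\mathcal K)\ge1-m/K^2$. Intersecting an arbitrary set with $\mathcal K$ thus gives Informal Theorem~\ref{inf:reg}.

\subsubsection{The Objective Function}

Let $\lambda$ be the least power of two with $\lambda\ge10\cdot9^N/\zeta$, and let $n=2\lambda-1$. The \emph{Gaussian box} is
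\[
x_v=\frac{g_0+v_1g_1+\dots+v_ng_n}{\sqrt{n+1}},\qquad v\in\{\pm1\}^n,
\]
where $g_0,\dots,g_n$ are independent with law $\gamma$. Each vertex has law $\gamma$. For bounded measurable $G\ge0$, define the weight of the box and the \emph{score} of $G$ by
\[
W_G=\prod_vG(x_v)^{\lambda/2^n},\qquad \Phi(G)=\frac{\E W_G}{(\E_\gamma G)^\lambda}.
\]
The score does not change when $G$ is multiplied by a positive constant. The next lemma is proved in Appendix~\ref{app:box}.

\begin{lemma}\label{l:box}
We have $\E W_G^2\le(\E_\gamma G)^{2\lambda}$. Moreover, $\Pr[x_v\in B\text{ for all }v]\ge\gamma(B)^{(n+1)^n}$ for every measurable $B$.
\end{lemma}

Let $\Pi_G$ be the law of the Gaussian box reweighted by $W_G/\E W_G$. By Lemma~\ref{l:box} and Cauchy--Schwarz, for every event $\mathcal E$ concerning the box,
\begin{equation}\label{e:cs}
\Phi(G)\le1\qquad\text{and}\qquad\Pi_G(\mathcal E)\le\frac{\Pr[\mathcal E]^{1/2}}{\Phi(G)} .
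\end{equation}
The first two derivatives of $\log\Phi$ along tilts of $G$ are proportional to the following linear and quadratic forms on $\cP_{4N}$:
\[
\ell_G(r)=\E_{\Pi_G}\overline r-\E_{\pi_G}r,\qquad q_G(r)=\lambda\Var_{\Pi_G}\overline r-\Var_{\pi_G}r .
\]

\subsubsection{Optimization of the Objective Function}

We use the parameters
\begin{gather*}
\kappa=\beta^{(n+1)^n},\qquad \nu=\frac14\Big(\frac{\kappa^2}{4C_0N}\Big)^{2N},\qquad \delta=\frac{\nu^2}{3\cdot49^N\lambda},\\
s=\frac{\delta}{12\lambda^2K^3},\qquad \omega=\frac{\delta s^2}{4},\qquad L=\frac{2^{n+7}}{(\kappa\omega)^2}.
\end{gather*}
Call $G$ \emph{admissible} if it vanishes outside $B$ and satisfies $0\le G\le L$, $\E_\gamma G\ge\kappa/4$ and $\Phi(G)\ge\kappa$. By Lemma~\ref{l:box}, $\one_B$ is admissible.

\begin{algorithm}[ht]
\caption{Regularization. Start from $G=\one_B$ and repeat.}\label{a:reg}
\begin{enumerate}
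\item Find $r\in\cP_{4N}$ with $\|r\|=1$ such that $|\ell_G(r)|\ge\delta$ or $q_G(r)\ge\delta$. Otherwise certify that
\begin{equation}\label{e:stop}
|\ell_G(r)|\le3\delta\|r\|\quad\text{and}\quad q_G(r)\le3\delta\|r\|^2\quad\text{for all }r\in\cP_{4N},
\end{equation}
and return $G$.
\item Estimate $\log\Phi(Ge^{sr})$ and $\log\Phi(Ge^{-sr})$ within $\omega/8$. Let $G'$ be the function with the larger estimate.
\item Compute an estimate $Z$ of $\E_\gamma G'$ within a factor of $2$. Replace $G$ by $\min(G'/Z,L)$.
\end{enumerate}
\end{algorithm}

Each step takes polynomial time when $G$ is admissible. In the Hermite basis, the entries of $\ell_G$ and $q_G$ are formed from expectations of polynomially bounded functions, divided by $\E_\gamma G\ge\kappa/4$ or by $\E W_G\ge\kappa(\kappa/4)^\lambda$. So we can estimate both forms within $\delta/2$ in operator norm. Step 1 then computes the norm of a vector and an approximate top eigenvector of a symmetric matrix. Since $sK\le1$, the functions $Ge^{\pm sr}$ are within a factor $e$ of $G$, and Steps 2 and 3 are estimates of the same kind.

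\begin{lemma}[\textsc{Progress}]\label{l:progress}
If $G$ is admissible and Step 1 finds $r$, then the new function is admissible and its score is at least $e^{\omega/2}\Phi(G)$.
\end{lemma}

\begin{proof}
Write $\pi=\pi_G$ and $\Pi=\Pi_G$, and let
\[
\Delta(t)=\log\Phi(Ge^{tr})-\log\Phi(G)=\log\E_\Pi e^{t\lambda\overline r}-\lambda\log\E_\pi e^{tr}.
\]
Then $\Delta(0)=0$, $\Delta'(0)=\lambda\ell_G(r)$ and $\Delta''(0)=\lambda q_G(r)$. Under $\Pi$ all vertices lie in $B$, so $r$ and $\overline r$ are bounded by $K$. If a variable is bounded by $b$, the second and third derivatives of its cumulant generating function are bounded by $b^2$ and $8b^3$. Hence $|\Delta''|\le2\lambda^2K^2$ and $|\Delta'''|\le16\lambda^3K^3$.

If $|\ell_G(r)|\ge\delta$, then one of $\Delta(\pm s)$ is at least $\lambda\delta s-\lambda^2K^2s^2\ge\lambda\delta s/2\ge\omega$. If $q_G(r)\ge\delta$, then the average of $\Delta(\pm s)$ is at least
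\[
\tfrac12\lambda\delta s^2-\tfrac83\lambda^3K^3s^3=\big(\tfrac12-\tfrac29\big)\lambda\delta s^2\ge\omega .
\]
In both cases Step 2 gives $\Phi(G')\ge e^{3\omega/4}\Phi(G)\ge\kappa$.

Let $\widetilde G=G'/Z$ and $G''=\min(\widetilde G,L)$. We have $\E_\gamma\widetilde G\in[1/2,2]$, so $\gamma(\widetilde G>L)\le2/L$. By \eqref{e:cs}, the probability under $\Pi_{\widetilde G}$ that some vertex has $\widetilde G(x_v)>L$ is at most $(2^{n+1}/L)^{1/2}/\kappa=\omega/8$. Therefore
\[
\E W_{G''}\ge(1-\omega/8)\E W_{\widetilde G}\ge e^{-\omega/4}\E W_{\widetilde G}.
\]
Since $\E_\gamma G''\le\E_\gamma\widetilde G$, this gives $\Phi(G'')\ge e^{\omega/2}\Phi(G)$. Finally, $\Phi(G'')\le1$ implies
\[
(\E_\gamma G'')^\lambda\ge\E W_{G''}\ge\tfrac12\kappa\,2^{-\lambda},
\]
so $\E_\gamma G''\ge\kappa/4$.
\end{proof}

\begin{lemma}[\textsc{Local Maxima are Regular}]\label{l:stationary}
If $G$ is admissible and satisfies \eqref{e:stop}, then items 2 and 3 of Theorem~\ref{t:reg} hold.
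\end{lemma}

\begin{proof}
We use the random box with law $\Pi=\Pi_G$. Its vertices have densities, and $\pi=\pi_G$ has bounded support because $B$ is bounded. Let $h\in\cP_N$ with $\|h\|=1$. Put $u=h^2$, $a=\E_\pi u$ and $\delta'=\nu^2/\lambda=3\cdot49^N\delta$. Fact~\ref{f:hyper} gives $\|u\|\le3^N$ and $\|u^2\|\le49^N$. Applying \eqref{e:stop} to $u$ and $u^2$, we get
\begin{equation}\label{e:three}
|\E_\Pi\overline u-a|\le\delta',\qquad
\E_\pi u^2\le\E_\Pi\overline{u^2}+\delta',\qquad
\lambda\Var_\Pi\overline u\le\E_\pi u^2+\delta' .
\end{equation}
Let $t=(\kappa^2/4C_0N)^N$. By Fact~\ref{f:cw} and \eqref{e:cs}, $\Pi(|h(x_v)|\le t)\le1/2$ for every $v$. Hence $\E_\Pi\overline u\ge t^2/2=2\nu$, and so $a\ge\nu$. This is the first bound of item 3. It also gives $\delta'\le a^2/\lambda$.

Let $Y=\E_\Pi(\overline u-a)^2$. On every box, Fact~\ref{f:hyper} for the cube gives $\overline{u^2}\le9^N(\overline u)^2$. Thus
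\begin{equation}\label{e:fourth}
\E_\pi u^2\le9^N\E_\Pi(\overline u)^2+\delta'\le2\cdot9^N(Y+a^2)+a^2 .
\end{equation}
Combining \eqref{e:three} and \eqref{e:fourth},
\[
Y\le\Var_\Pi\overline u+\delta'^2\le\frac{2\cdot9^N(Y+a^2)+3a^2}{\lambda}.
\]
Since $\lambda\ge4\cdot9^N$, we conclude that $Y\le10\cdot9^Na^2/\lambda\le\zeta a^2$, which is item 2. Substituting $Y\le a^2$ in \eqref{e:fourth} gives the second bound of item 3.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:reg}]
The score starts at $\kappa$ or more and never exceeds $1$. By Lemma~\ref{l:progress}, Algorithm~\ref{a:reg} makes at most $2\log(1/\kappa)/\omega$ updates, and its output is admissible. Lemma~\ref{l:stationary} gives the remaining items. Each update appends to the circuit for $G$ one evaluation of a polynomial and a constant number of other operations.
\end{proof}

\subsection{Polynomial Certificates under Regular Distributions}\label{sec:cert}

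For polynomials $p_1,\dots,p_k$ and $y\in\{\pm1\}^k$, let $R_y=\{x:y_ip_i(x)>0\text{ for all }i\}$. Any Boolean combination of the inequalities $p_i\ge0$ is constant on $R_y$.

\begin{theorem}[\textsc{One-Sided Certificate}]\label{t:cert}
For all $k,D$ there are $N$ and $\zeta$ with the following property. Let $\pi$ be $(N,\zeta)$-regular and let $p_1,\dots,p_k\in\cP_D$ be nonzero. Then there are $y\in\{\pm1\}^k$ and $h_0,\dots,h_k\in\cP_N$ such that
\[
h_0^2\le\sum_{i=1}^kh_i^2\ \text{ at every point outside }R_y,\qquad\text{and}\qquad\sum_{i=1}^k\E_\pi h_i^2<\frac12\E_\pi h_0^2 .
\]
\end{theorem}

We write $p^a=\prod_ip_i^{a_i}$. The idea is to find a monomial weight $p^{2a}$ under which every $|p_i|$ is nearly constant, and then to select the signs. Hypercontractivity alone does not give such a weight, because the $p_i$ may be large on different parts of the space. The next lemma shows that on a cube only boundedly many such parts matter.

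\begin{lemma}[\textsc{Few Scales}]\label{l:scales}
For all $k,D$ there are $M$ and $C_1$ with the following property. For every $n$ and all nowhere vanishing polynomials $P_1,\dots,P_k$ of degree at most $D$ on $\{\pm1\}^n$, there is a nonempty set $\mathcal Z\subseteq\R^k$ with $|\mathcal Z|\le M$ such that for all integers $A\ge2$ and all $a\in\{0,\dots,A\}^k$,
\[
\Big|\log\E_vP(v)^{2a}-2\max_{z\in\mathcal Z}\langle a,z\rangle\Big|\le C_1A\log A .
\]
\end{lemma}

A convex function with such an approximation must be almost affine near some point.

\begin{lemma}[\textsc{Flat Point}]\label{l:flat}
For all $k,M,C_2$ and $\eta>0$ there is an integer $A\ge2$ with the following property. Let $\Psi:[0,A]^k\to\R$ be convex. Suppose that at all integer points it is within $C_2A\log A$ of a maximum of at most $M$ linear functions. Then there are $a\in\{2,\dots,A-2\}^k$ and $b\in\R^k$ such that
\[
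0\le\Psi(a+w)-\Psi(a)-\langle b,w\rangle\le\eta\qquad\text{for all }w\in\{0,1,2\}^k .
\]
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:cert}.

\begin{proof}[Proof of Theorem~\ref{t:cert}]
Choose $\eta>0$ with $k2^{k+1}(e^\eta-1)<1/2$. Take $M,C_1$ from Lemma~\ref{l:scales}, and take $A$ from Lemma~\ref{l:flat} with $C_2=C_1+1$. Set
\[
N=D(kA+k+1),\qquad\zeta=\frac1{8(A+1)^k}.
\]
The function $\Psi(a)=\log\E_\pi\prod_i|p_i|^{2a_i}$ is finite on $[0,A]^k$, since $\pi$ has a density and bounded support. It is convex by H\"older's inequality.

Apply Definition~\ref{d:reg} to $h=p^a$ for each $a\in\{0,\dots,A\}^k$. By Chebyshev's inequality and a union bound, with probability at least $1/2$ the random box satisfies
\[
\tfrac12\E_\pi p^{2a}\le\overline{p^{2a}}\le\tfrac32\E_\pi p^{2a}\qquad\text{for all these }a .
\]
Almost surely no $p_i$ vanishes at a vertex. Fix a box with both properties, and apply Lemma~\ref{l:scales} to $P_i(v)=p_i(x_v)$. At integer points, $\Psi$ is within $C_1A\log A+\log2\le C_2A\log A$ of a maximum of at most $M$ linear functions. Let $a$ and $b$ be given by Lemma~\ref{l:flat}.

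Put $t_i=e^{-b_i/2}p_i$, and let $\E_a$ denote expectation under $\pi$ reweighted by $p^{2a}/\E_\pi p^{2a}$. The conclusion of Lemma~\ref{l:flat} reads
\begin{equation}\label{e:flat}
1\le\E_at^{2w}\le e^\eta\qquad\text{for all }w\in\{0,1,2\}^k .
\end{equation}
For $y\in\{\pm1\}^k$ define the following polynomials in $\cP_N$:
\[
h_{y,0}=p^a\prod_{j=1}^k(1+y_jt_j),\qquad h_{y,i}=(1-y_it_i)\,h_{y,0}\quad(1\le i\le k).
\]
At a point outside $R_y$ some $y_it_i$ is at most $0$, and then $h_{y,0}^2\le h_{y,i}^2$. So the first property holds for every $y$.

Averaging over a uniformly random $y$ gives
\[
\E_yh_{y,0}^2=p^{2a}\prod_j(1+t_j^2),\qquad
\E_yh_{y,i}^2=p^{2a}(1-t_i^2)^2\prod_{j\ne i}(1+t_j^2).
\]
The first expression has mean at least $\E_\pi p^{2a}$ under $\pi$. Expand $(1-t_i^2)^2\prod_{j\ne i}(1+t_j^2)$ in the monomials $t^{2w}$. The coefficients sum to $0$, and their absolute values sum to $2^{k+1}$. By \eqref{e:flat}, the second expression has mean at most $2^{k+1}(e^\eta-1)\E_\pi p^{2a}$. By the choice of $\eta$, the second property holds on average over $y$, and hence for some $y$.
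\end{proof}

\subsection{Recovering the Set}\label{sec:set}

We now prove Theorem~\ref{t:pac}. Take $N$ and $\zeta$ from Theorem~\ref{t:cert}, and let $m=\dim\cP_{4N}$. Set
\[
\eps_0=1/\lceil6/\eps\rceil,\qquad K=\sqrt{m/\eps_0},\qquad\beta=\eps_0^2/6 .
\]
The set $\mathcal K$ of \eqref{e:ball} then has mass at least $1-\eps_0$. Let $\kappa,\nu,L$ be the numbers of Theorem~\ref{t:reg} for these parameters, and let
\[
\theta=\frac{\eps_0\nu\kappa}{96\cdot3^NLK\sqrt m}.
\]
Then $1/\theta\le\poly(d/\eps)$ and $\theta\le\eps_0$. Divide $[\eps_0,1-\eps_0]$ into at most $6/\eps_0$ intervals of length $\eps_0/6$. Write $f=\one_S$.

\begin{algorithm}[ht]
\caption{Set recovery. Start from $F=0$ and repeat at most $\lceil\theta^{-2}\rceil+1$ times.}\label{a:set}
\begin{enumerate}
\item For each interval $J$, estimate the mass of $B_J=\mathcal K\cap\{F\in J\}$ within $\eps_0^2/12$.
\item If some estimate is at least $\eps_0^2/4$, run Algorithm~\ref{a:reg} on one such $B_J$ to obtain $G$. Let the test functions be $GH_I/(LK)$ for $|I|\le2N$. Otherwise let the only test function be $2\cdot\one\{F\ge1/2\}-1$.
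\item For each test function $\varphi$, estimate $\E_\gamma[(f-F)\varphi]$ within $\theta$, using the oracle.
\item If some estimate exceeds $2\theta$ in absolute value, replace $F$ by $F\pm\theta\varphi$, with the sign of the estimate, and clip its values to $[0,1]$. Otherwise stop.
\end{enumerate}
Return $\wh S=\{F\ge1/2\}$.
\end{algorithm}

All test functions take values in $[-1,1]$, and oracle tolerance $\theta/2$ suffices for Step 3. When Algorithm~\ref{a:reg} is called, $\gamma(B_J)\ge\beta$, so Theorem~\ref{t:reg} applies.

\begin{lemma}\label{l:weak}
Whenever Step 2 calls Algorithm~\ref{a:reg}, some test function satisfies $|\E_\gamma[(f-F)\varphi]|\ge4\theta$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{t:cert} to $\pi=\pi_G$ and the polynomials that define $S$. Let $u=h_0^2-\sum_{i\ge1}h_i^2$ and $b=\E_\pi h_0^2>0$. Then $u\in\cP_{2N}$, $u\le0$ outside $R_y$, and
\[
\E_\pi u\ge\frac b2,\qquad\E_\pi|u|\le\frac{3b}2,\qquad\|u\|\le3^N\sum_{i\ge0}\|h_i\|^2\le\frac{3^N}{\nu}\cdot\frac{3b}2 .
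\]
The last bound uses Fact~\ref{f:hyper} and item 3 of Theorem~\ref{t:reg}.

The function $f$ is constant on $R_y$. Suppose it is $0$ there. Then $fu\le0$ everywhere. Under $\pi$, the values of $F$ lie in an interval of length $\eps_0/6$ whose left endpoint is at least $\eps_0$. Hence
\[
\E_\pi[(F-f)u]\ge\E_\pi[Fu]\ge\eps_0\cdot\frac b2-\frac{\eps_0}6\cdot\frac{3b}2=\frac{\eps_0b}4 .
\]
If $f=1$ on $R_y$, the same argument applies to $1-f$ and $1-F$. In both cases
\[
|\E_\pi[(f-F)u]|\ge\frac{\eps_0\nu}{6\cdot3^N}\|u\| .
\]
Expanding $u$ in the Hermite basis, we find $|I|\le2N$ with $|\E_\pi[(f-F)H_I]|\ge\eps_0\nu/(6\cdot3^N\sqrt m)$. Multiplying by $\E_\gamma G/(LK)\ge\kappa/(4LK)$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pac}]
At an update, the signed correlation is at least $\theta$. Since $|\varphi|\le1$ and clipping does not increase the error, $\|f-F\|^2$ decreases by at least $2\theta^2-\theta^2=\theta^2$. So there are at most $\theta^{-2}$ updates, and the algorithm stops in Step 4.

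By Lemma~\ref{l:weak}, the last round did not call Algorithm~\ref{a:reg}. Hence every $B_J$ has mass at most $\eps_0^2/3$. It follows that $\gamma(\eps_0\le F\le1-\eps_0)\le3\eps_0$, and so $\E_\gamma\min(F,1-F)\le3\eps_0$. The test function of that round is $\varphi=2\cdot\one_{\wh S}-1$, and pointwise
\[
(F-f)\varphi=\one_{S\triangle\wh S}-\min(F,1-F).
\]
The mean of the left side is at most $3\theta$. Therefore $\gamma(S\triangle\wh S)\le3\eps_0+3\theta\le\eps$.

It remains to bound the cost of evaluating $F$. By Theorem~\ref{t:reg}, the new value $F(x)$ is computed from $x$ and the old value $F(x)$, at the same point, with $\poly(d/\eps)$ operations. The circuit thus grows additively and has size $\poly(d/\eps)$ throughout. This also bounds the cost of each membership test for $B_J$, so the total time is $\poly(d/\eps)$.
\end{proof}

\subsection{Truncated Samples from an Unknown Gaussian}

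We first remove the need for negative examples.

\begin{lemma}\label{l:positive}
Let $S\in\cC_{k,D}$ and $\gamma(S)\ge\alpha$. Given samples from $\gamma_S=\N(0,I,S)$, in time $\poly(d/\alpha\eps)$ we can find a circuit for $\wh S$ such that $\gamma(S\triangle\wh S)\le\eps$ with probability at least $97\%$.
\end{lemma}

\begin{proof}
Let $\eps'=\eps/9$, and let $\tau$ be the tolerance that Theorem~\ref{t:pac} requires for accuracy $\alpha\eps'$. Note that $\E_\gamma[\one_S\varphi]=\gamma(S)\E_{\gamma_S}\varphi$. For each $\wh\alpha$ in a $\tau/2$-net of $[0,1]$, run that algorithm within its time bound. Answer each query by $\wh\alpha$ times an estimate of $\E_{\gamma_S}\varphi$ with error $\tau/2$, obtained from fresh samples. For one value of $\wh\alpha$ this is a valid oracle. So one of the outputs $T$ satisfies $\gamma_S(T)\ge1-\eps'$ and $\gamma(T)\le\gamma(S)+\eps'$.

Estimate $\gamma_S(T)$ and $\gamma(T)$ within $\eps'$ for every output $T$. Among those whose first estimate is at least $1-2\eps'$, let $\wh S$ minimize the second. Then $\gamma(S\setminus\wh S)\le3\eps'$ and $\gamma(\wh S)\le\gamma(S)+3\eps'$. Hence
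\[
\gamma(S\triangle\wh S)=\gamma(\wh S)-\gamma(S)+2\gamma(S\setminus\wh S)\le9\eps' .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Nonnegative functions $\phi,\phi'$ with positive integrals give normalized densities at total variation distance at most $\|\phi-\phi'\|_1/\|\phi\|_1$. Hence, for probability measures $P,Q$ and sets $S,T$,
\begin{equation}\label{e:tv}
\dtv\big(P(\cdot\mid S),Q(\cdot\mid T)\big)\le\frac{P(S\triangle T)+2\dtv(P,Q)}{P(S)} .
\end{equation}
Let $M$ be the number of samples used by Lemma~\ref{l:positive} with mass bound $\alpha/2$ and accuracy $\alpha\eps/4$. Let $P=\N(\mu,\Sigma)$. Use Theorem~\ref{t:vw} to find $Q=\N(\wh\mu,\wh\Sigma)$ with $\dtv(P,Q)\le\xi=\alpha\eps/(200M)$. Then $\wh\Sigma$ has full rank and $Q(S)\ge\alpha/2$.

By \eqref{e:tv} with $T=S$, a fresh sequence of $M$ samples is within total variation distance $1/100$ of $M$ samples from $Q(\cdot\mid S)$. Apply the map $x\mapsto\wh\Sigma^{-1/2}(x-\wh\mu)$, which sends $Q$ to $\gamma$ and preserves $\cC_{k,D}$. Run Lemma~\ref{l:positive} and map its output back. With probability at least $90\%$ overall, $Q(S\triangle\wh S)\le\alpha\eps/4$. Then $P(S\triangle\wh S)\le\alpha\eps/4+\xi\le\eps$. By \eqref{e:tv}, the truncated distributions are at distance at most $(\alpha\eps/4+3\xi)/\alpha\le\eps$.
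\end{proof}

\section{Recovering the Parameters vs Recovering the Set}

For semialgebraic truncation of constant complexity, both tasks can now be solved in polynomial time. Three differences remain. First, the parameters can be estimated with an exponent of $d$ that is linear in $kD$ \cite{VW26}, while our exponent for the set is far larger. Second, our output is a circuit and not a member of $\cC_{k,D}$. Third, Theorem~\ref{t:vw} needs only that the boundary of $S$ lies on a hypersurface of constant degree. Such a set may be an arbitrary union of connected components of the complement of the hypersurface. Theorem~\ref{t:reg} does not depend on $S$, but Theorem~\ref{t:cert} uses the signs of finitely many polynomials, and we do not know how to extend it to these sets.

\begin{thebibliography}{DKMRT26}\small

\bibitem[Bor82]{Bor82} C.~Borell. Positivity improving operators and hypercontractivity. \emph{Math. Z.}, 180:225--234, 1982.

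\bibitem[CW01]{CW01} A.~Carbery and J.~Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$. \emph{Math. Res. Lett.}, 8(3):233--248, 2001.

\bibitem[DGTZ18]{DGTZ18} C.~Daskalakis, T.~Gouleakis, C.~Tzamos, and M.~Zampetakis. Efficient statistics, in high dimensions, from truncated samples. In \emph{FOCS}, 2018.

\bibitem[DKMRT26]{DKMRT26} I.~Diakonikolas, D.~M.~Kane, M.~Ma, L.~Ren, and T.~Tran. Beyond multi-index models: Learning intersections of degree-2 PTFs. arXiv:2611.05114, 2026.

\bibitem[DKPZ24]{DKPZ24} I.~Diakonikolas, D.~M.~Kane, T.~Pittas, and N.~Zarifis. Statistical query lower bounds for learning truncated Gaussians. In \emph{COLT}, 2024.

\bibitem[DKS18]{DKS18} I.~Diakonikolas, D.~M.~Kane, and A.~Stewart. Learning geometric concepts with nasty noise. In \emph{STOC}, 2018.

\bibitem[DS14]{DS14} A.~De and R.~A.~Servedio. Efficient deterministic approximate counting for low-degree polynomial threshold functions. In \emph{STOC}, 2014.

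\bibitem[Eld13]{Eld13} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.}, 23:532--569, 2013.

\bibitem[Fis31]{Fis31} R.~A.~Fisher. Properties and applications of Hh functions. \emph{Mathematical Tables}, 1, 1931.

\bibitem[Gal97]{Gal97} F.~Galton. An examination into the registered speeds of American trotting horses, with remarks on their value as hereditary data. \emph{Proc. Royal Soc. London}, 62:310--315, 1897.

\bibitem[GGMT25]{GGMT25} W.~T.~Gowers, B.~Green, F.~Manners, and T.~Tao. On a conjecture of Marton. \emph{Ann. of Math.}, 201(2), 2025.

\bibitem[Gow01]{Gow01} W.~T.~Gowers. A new proof of Szemer\'edi's theorem. \emph{Geom. Funct. Anal.}, 11:465--588, 2001.

\bibitem[GRS90]{GRS90} R.~L.~Graham, B.~L.~Rothschild, and J.~H.~Spencer. \emph{Ramsey Theory}. Wiley, second edition, 1990.

\bibitem[HKRR18]{HKRR18} \'U.~H\'ebert-Johnson, M.~P.~Kim, O.~Reingold, and G.~N.~Rothblum. Multicalibration: Calibration for the (computationally-identifiable) masses. In \emph{ICML}, 2018.

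\bibitem[Kan11a]{Kan11} D.~M.~Kane. The Gaussian surface area and noise sensitivity of degree-$d$ polynomial threshold functions. \emph{Computational Complexity}, 20(2):389--412, 2011.

\bibitem[Kan11b]{Kan11b} D.~M.~Kane. $k$-independent Gaussians fool polynomial threshold functions. In \emph{CCC}, 2011.

\bibitem[Kan12]{Kan12} D.~M.~Kane. A structure theorem for poorly anticoncentrated Gaussian chaoses and applications to the study of polynomial threshold functions. In \emph{FOCS}, 2012.

\bibitem[KOS08]{KOS08} A.~R.~Klivans, R.~O'Donnell, and R.~A.~Servedio. Learning geometric concepts via Gaussian surface area. In \emph{FOCS}, 2008.

\bibitem[KTZ19]{KTZ19} V.~Kontonis, C.~Tzamos, and M.~Zampetakis. Efficient truncated statistics with unknown truncation. In \emph{FOCS}, 2019.

\bibitem[LMZ24]{LMZ24} J.~H.~Lee, A.~Mehrotra, and M.~Zampetakis. Efficient statistics with unknown truncation, polynomial time algorithms, beyond Gaussians. In \emph{FOCS}, 2024.

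\bibitem[LSSW26]{LSSW26} H.~Liu, D.~N.~Sridharan, D.~Steurer, and M.~Wiedmer. Fast algorithms for learning a Gaussian under halfspace truncation with optimal sample complexity. arXiv:2606.27298, 2026.

\bibitem[O'D14]{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[She13]{She13} A.~A.~Sherstov. The intersection of two halfspaces has high threshold degree. \emph{SIAM J. Comput.}, 42(6):2329--2374, 2013.

\bibitem[TTV09]{TTV09} L.~Trevisan, M.~Tulsiani, and S.~Vadhan. Regularity, boosting, and efficiently simulating every high-entropy distribution. In \emph{CCC}, 2009.

\bibitem[Vem10]{Vem10} S.~Vempala. Learning convex concepts from Gaussian distributions with PCA. In \emph{FOCS}, 2010.

\bibitem[VW26]{VW26} A.~V\'ari-Kakas and M.~Wiedmer. A general approach to polynomial-time truncated learning via low-degree moments. arXiv:2612.08812, 2026.

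\end{thebibliography}

\appendix

\section{Missing Proofs of Section~\ref{sec:reg}}\label{app:box}

\subsection*{Proof of Lemma~\ref{l:box}}

\emph{Upper bound.} Since $n+1$ is a power of two, there is a Hadamard matrix of order $n+1$ whose first column is all ones. Write its rows as $(1,u)$ for $u\in\mathcal H\subseteq\{\pm1\}^n$. Let $\circ$ denote the coordinatewise product. For each $w\in\{\pm1\}^n$, the $n+1$ vectors $(1,w\circ u)$ are orthogonal, so the points $x_{w\circ u}$, $u\in\mathcal H$, are independent. Each $v$ equals $w\circ u$ for exactly $n+1=2\lambda$ pairs $(w,u)$. By the inequality of arithmetic and geometric means,
\[
W_G^2=\prod_w\Big(\prod_{u\in\mathcal H}G(x_{w\circ u})\Big)^{1/2^n}\le2^{-n}\sum_w\prod_{u\in\mathcal H}G(x_{w\circ u}).
\]
The right side has mean $(\E_\gamma G)^{2\lambda}$.

\emph{Lower bound.} Let $(y_j^{+1},y_j^{-1})$, $j\in[n]$, be independent pairs of standard Gaussian vectors with correlation $\rho=-(n-1)/(n+1)$. The family $n^{-1/2}\sum_jy_j^{v_j}$ has the same law as the Gaussian box. Indeed, in both families, vertices at Hamming distance $t$ have correlation $1-2t/(n+1)$. We use this representation.

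Let $I_j$ be the probability that $x_v\in B$ for all $v$ with $v_{j+1}=\dots=v_n=1$. Thus $I_0=\gamma(B)$. Condition on all the pairs except the $j$-th. The event defining $I_{j-1}$ then has the form $\{y_j^{+1}\in A\}$, for a set $A$ that depends on the other pairs. The event defining $I_j$ is $\{y_j^{+1}\in A,\ y_j^{-1}\in A\}$. Since $2/(1-|\rho|)=n+1$, Fact~\ref{f:reverse} and Jensen's inequality give
\[
I_j\ge\E\big[\gamma(A)^{n+1}\big]\ge I_{j-1}^{\,n+1}.
\]
Hence $I_n\ge\gamma(B)^{(n+1)^n}$. \qed

\section{Missing Proofs of Section~\ref{sec:cert}}\label{app:cert}

\subsection*{Proof of Lemma~\ref{l:scales}}

All constants in this proof depend only on $k$ and $D$. Let $\vol$ be the uniform measure on $\{\pm1\}^n$. Define
\[
X(v)=(\log|P_1(v)|,\dots,\log|P_k(v)|),\qquad U(z)=\{v:X_i(v)\ge z_i\text{ for all }i\}.
\]
For a scalar $t$, the vector $z-t$ is obtained by subtracting $t$ from every coordinate of $z$. Let $R$ be given by Fact~\ref{f:unions} for $k$ colors and $D+1$ sets. Let $T$ be the average of the operators $T_{1-|I|/R}$ over the nonempty sets $I\subseteq[R]$. We view $T$ as a random walk on the cube.

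The first claim says that one step of this walk has a constant chance of keeping all $k$ polynomials large at once. Let $c_1=(D+1)\log2$.

\begin{claim}\label{c:step}
From every $v$, one step of $T$ lands in $U(X(v)-c_1)$ with probability at least $2^{-R}$.
\end{claim}

\begin{proof}
Assign each coordinate independently to one of $R$ blocks, with probability $1/(2R)$ each, or to no block. For $I\subseteq[R]$, let $v^I$ be $v$ with the blocks in $I$ flipped. Then $v^I$ is distributed as one step of $T_{1-|I|/R}$. It suffices to show that for every assignment, some nonempty $I$ has $v^I\in U(X(v)-c_1)$.

Suppose not. Color each nonempty $I$ by an index $i$ with $|P_i(v^I)|<2^{-(D+1)}|P_i(v)|$. By Fact~\ref{f:unions}, there are disjoint nonempty $I_1,\dots,I_{D+1}$ all of whose nonempty unions have the same color $i$. The value $P_i(v^I)$ is a polynomial of degree at most $D$ in the indicator vector of $I$. Hence its differences of order $D+1$ vanish:
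\[
\sum_{J\subseteq[D+1]}(-1)^{|J|}P_i\big(v^{\bigcup_{j\in J}I_j}\big)=0 .
\]
The term with $J=\emptyset$ is $P_i(v)$. The other terms have total absolute value less than $|P_i(v)|$. This is a contradiction.
\end{proof}

Next we discretize the sets $U(z)$.

\begin{claim}\label{c:round}
Let $\eta>0$. To every $z$ with $U(z)\ne\emptyset$ we can assign $z^-$ and $z^+$ such that $z^+\ge z$ coordinatewise, $U(z^+)\subseteq U(z)\subseteq U(z^-)$, and the three volumes satisfy
\[
\vol U(z^-)-k\eta\le\vol U(z)\le\vol U(z^+)+k\eta .
\]
Each of $z^-$ and $z^+$ takes at most $\lceil1/\eta\rceil^k$ values.
\end{claim}

\begin{proof}
For each $i$, group the values $t$ attained by $X_i$ according to $\lceil\vol(X_i\ge t)/\eta\rceil$. There are at most $\lceil1/\eta\rceil$ groups. Raise $z_i$ to the least attained value that is at least $z_i$; this does not change $U(z)$. Let $z_i^-$ and $z_i^+$ be the smallest and the largest value in its group. Changing one coordinate within its group changes the volume by at most $\eta$.
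\end{proof}

\begin{claim}\label{c:grow}
There are constants $c_2$ and $c_3\in(0,1]$ such that every nonempty $Y\subseteq\{\pm1\}^n$ contains a point $v$ with $\vol U(X(v)-c_2)\ge c_3\sqrt{\vol Y}$.
\end{claim}

\begin{proof}
Let $q=2k+4$. Choose $j\ge 1$ with $(1-1/R)^j\le(q-1)^{-1/2}$, and set $c_2=jc_1$. The operator $T^j$ is an average of operators $T_\rho$ with $0\le\rho\le(1-1/R)^j$. By Fact~\ref{f:hyper}, $\|T^jf\|_q\le\|f\|_2$ for every $f$.

Let $\eta=\max_{v\in Y}\vol U(X(v)-c_2)>0$. Apply Claim~\ref{c:round} with $\eta/k$. We get a family of at most $(2k/\eta)^k$ sets, each of volume at most $2\eta$, such that for every $v\in Y$ some member $U$ contains $U(X(v)-c_2)$. Applying Claim~\ref{c:step} $j$ times gives $(T^j\one_U)(v)\ge2^{-Rj}$ for this member. For a fixed $U$, Markov's inequality bounds the volume of such points $v$ by $2^{Rjq}(2\eta)^{q/2}$. Therefore
\[
\vol Y\le(2k/\eta)^k\,2^{Rjq}(2\eta)^{k+2}=O(\eta^2).\qedhere
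\]
\end{proof}

We can now define $\mathcal Z$. Let $c_4=c_3^2/e$ and apply Claim~\ref{c:round} with $\eta=c_4/(2k)$. Set
\[
\mathcal Z=\{z^+:\vol U(z)\ge c_4\}.
\]
This set is nonempty and has at most $M=\lceil2k/c_4\rceil^k$ elements. Every $z\in\mathcal Z$ satisfies $\vol U(z)\ge c_4/2$. So for $a\in\{0,\dots,A\}^k$,
\[
\log\E_vP^{2a}\ge2\max_{z\in\mathcal Z}\langle a,z\rangle+\log(c_4/2).
\]

For the other direction, let $Y_0=\{v:P(v)^{2a}\ge\frac12\E P^{2a}\}$. The polynomial $P^a$ has degree at most $DkA$. By Fact~\ref{f:hyper} and the Paley--Zygmund inequality, $\vol Y_0\ge\frac149^{-DkA}$. Given $Y_t$, let $v_t\in Y_t$ be the point from Claim~\ref{c:grow}, and put
\[
z_{t+1}=X(v_t)-c_2,\qquad Y_{t+1}=U(z_{t+1}).
\]
By induction, for $t\ge1$ we have $z_t\ge X(v_0)-tc_2$ coordinatewise and $\vol Y_t\ge c_3^2(\vol Y_0)^{2^{-t}}$.

Take the least $t\ge1$ with $2^t\ge\log(4\cdot9^{DkA})$, so that $t=O(\log A)$. Then $\vol U(z_t)\ge c_4$, and hence $z_t^+\in\mathcal Z$. Since $a\ge0$ and $v_0\in Y_0$,
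\[
2\langle a,z_t^+\rangle\ge2\langle a,X(v_0)\rangle-2tc_2kA\ge\log\E_vP^{2a}-\log2-O(A\log A).
\]
The two bounds prove the lemma. \qed

\subsection*{Proof of Lemma~\ref{l:flat}}

Let $J=(k+1)M^2+1$ and $A=Js$, where $s$ is a large multiple of $8$. Divide $[0,A]^k$ into $J^k$ cubes of side $s$. A hyperplane meets at most $(k+1)J^{k-1}$ of them: it meets at most $k+1$ cubes in each column parallel to the largest coordinate of its normal. There are at most $M^2$ hyperplanes on which two distinct linear functions of the maximum agree. So some cube $Q$ meets none of them, and the maximum equals a single linear function on $Q$.

Subtract this function from $\Psi$, and call the result $\widetilde\Psi$. It is convex and has the same second differences as $\Psi$. At the integer points of $Q$ it is bounded in absolute value by $E=C_2A\log A$. Let $Q'$ be the set of integer points in the cube of side $s/2$ concentric with $Q$. For $a\in Q'$ and nonzero $w\in\{0,1,2\}^k$, let
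\[
\Delta_w(a)=\Psi(a+w)-2\Psi(a)+\Psi(a-w)\ge0 .
\]

Fix $w$ and split $Q'$ into maximal arithmetic progressions with step $w$. There are at most $2k(s/2+1)^{k-1}$ of them. Each can be continued for $s/8$ steps in both directions inside $Q$. Along one progression, the sum of $\Delta_w$ telescopes to the two outward first differences of $\widetilde\Psi$ at its ends. By convexity, each of these is at most $2E/(s/8)$. Hence the average of $\Delta_w$ over $Q'$ is at most
\[
\frac{2k}{s/2+1}\cdot\frac{32E}{s}\le\frac{128kE}{s^2}.
\]
Summing over $w$, we find $a\in Q'$ with $\Delta_w(a)\le3^k\cdot128kE/s^2$ for all $w$. Since $E=O(s\log s)$, this is at most $\eta$ for a large enough $s$ that depends only on $k,M,C_2,\eta$.

Let $b$ be a subgradient of $\Psi$ at the interior point $a$. The two numbers
\[
\Psi(a+w)-\Psi(a)-\langle b,w\rangle\qquad\text{and}\qquad\Psi(a-w)-\Psi(a)+\langle b,w\rangle
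\]
are nonnegative and sum to $\Delta_w(a)$. So the first lies in $[0,\eta]$. \qed

\end{document}
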